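# The transfinite asymptotic dimensions of groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu, Zhu and Radul showed that every countable ordinal is the transfinite asymptotic dimension of a metric space. We show that it is the transfinite asymptotic dimension of a countable group, and that the ordinals attained by finitely generated groups are exactly the countable non-limit ordinals. We also determine the possible pairs of values of trasdim and coasdim. Our upper bound shows that countable solvable groups have asymptotic property C. Our lower bound shows that the first Grigorchuk group and Thompson's group $F$ have neither asymptotic property C nor finite decomposition complexity.

## 1. Introduction

Radul [R] introduced the transfinite asymptotic dimension, trasdim. It extends the asymptotic dimension asdim. It is a countable ordinal when the space has asymptotic property C, and is $\infty$ otherwise. Wu and Zhu [WZ1] introduced a second extension, the complementary-finite asymptotic dimension coasdim.

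### Previous results

The strongest realization theorem I know of is the following.

**Theorem (Wu–Zhu–Radul [WZR]).** *For every countable ordinal $\xi$ there is a metric space $X_\xi$ with $\operatorname{trasdim}X_\xi=\operatorname{coasdim}X_\xi=\xi$.*

These spaces are disjoint unions of specially chosen subsets of lattices. Spaces with trasdim $\omega$ and larger coasdim appear in [WZ1].

Less was known for groups. Asymptotic property C holds for $\bigoplus_{\mathbb N}\mathbb Z$ (Yamauchi [Y]) and for countable direct sums of countable groups of finite asymptotic dimension (Davila [Da]). It is preserved by finite products [Da, BN] and by extensions with kernel of finite asymptotic dimension [BN]. Zhu and Wu [ZW] proved $\operatorname{trasdim}(\mathbb Z\wr\mathbb Z)\le\omega+1$. I know of no group previously shown to satisfy $\omega+1<\operatorname{trasdim}G<\infty$.

### New results

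Countable groups carry proper left-invariant metrics. We do not count $0$ as a limit ordinal. Every ordinal is uniquely of the form $\omega\alpha+n$ with $n$ finite.

**Theorem A.** *Let $\xi$ be a countable ordinal.*

1. *There is a countable elementary amenable group with trasdim equal to $\xi$.*
2. *There is a finitely generated group with trasdim equal to $\xi$ if and only if $\xi$ is not a limit ordinal. In that case the group can be chosen elementary amenable and generated by four elements.*

**Theorem B.** *A countable solvable group of derived length $d$ has trasdim at most $\omega d$, and so has asymptotic property C. If $W_0=\mathbb Z$ and $W_{d+1}=W_d\wr\mathbb Z$, then*
$$\operatorname{trasdim}(W_d^{\,n})=\omega d+n\qquad(d\ge0,\ n\ge1).$$

The next theorem realizes the remaining value $\infty$ by a finitely generated amenable group. Straight finite decomposition complexity (sFDC, defined in Section 4) follows from asymptotic property C and also from finite decomposition complexity (FDC), and it implies property A [DZ].

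**Theorem C.** *Let $G$ be an infinite finitely generated group such that $G\times G$ coarsely embeds in $G$. Then $\operatorname{trasdim}G=\infty$, and $G$ does not have sFDC. This applies to the first Grigorchuk group and to Thompson's group $F$.*

The Grigorchuk group is amenable, so it has property A. Thus property A does not imply sFDC, which settles a question left open in [DZ]. Also, the theorem of Guentner, Tessera and Yu that elementary amenable groups have FDC [GTY] does not extend to amenable groups. The Grigorchuk group was known to have infinite asymptotic dimension [S]. Failure of FDC for $F$ was known for the non-proper word metric of its infinite generating set [WC].

The coasdim of a countable group is always finite or $\infty$ (Lemma 7.1), so it cannot be included in Theorem A. For metric spaces we obtain the full range of pairs.

**Theorem D.** *Let each of $\xi,\eta$ be a countable ordinal or $\infty$. There is a nonempty metric space with trasdim $\xi$ and coasdim $\eta$ if and only if $\xi=\eta<\omega$ or $\omega\le\xi\le\eta$.*

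Only Theorem D uses the theorem of [WZR].

## 2. Trees and ranks

Products of metric spaces carry the sum metric. For $Y\subseteq X$, let $Y^{+t}$ be the set of points at distance at most $t$ from some point of $Y$. A map $h$ is *bornologous* if $d(hx,hy)\le\rho(d(x,y))$ for some nondecreasing function $\rho$.

A *graph* means the vertex set of a connected graph with its path metric. Finitely generated groups are graphs in this sense. Any two proper left-invariant metrics on a countable group are coarsely equivalent, and injective homomorphisms are coarse embeddings.

The *$r$-components* of $Y$ are the classes of the equivalence relation on $Y$ generated by $d(x,y)\le r$. Call $Y$ *$r$-small* if its $r$-components are uniformly bounded. Note that
$$Y\text{ is }(r+2t)\text{-small}\ \Longrightarrow\ Y^{+t}\text{ is }r\text{-small}.\tag{1}$$

A *tree* is a nonempty set $T$ of finite sequences of positive integers, closed under taking initial segments. For $\sigma\in T$ put
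$$\operatorname{rk}_T\sigma=\sup\{\operatorname{rk}_T(\sigma r)+1:\sigma r\in T\},$$
with value $\infty$ if $\sigma$ lies on an infinite branch. Put $\operatorname{rk}_T\sigma=-1$ for $\sigma\notin T$, and $\operatorname{rk}T=\operatorname{rk}_T\varnothing$. A map of trees that preserves proper initial segments cannot decrease ranks.

For a nonempty metric space $X$, let $T(X)$ be the tree of sequences $(r_1,\dots,r_m)$ for which $X$ is **not** a union $Y_1\cup\dots\cup Y_m$ with each $Y_i$ being $r_i$-small.

Radul's definition says that $\operatorname{trasdim}X$ is the rank of the subtree of sequences with distinct entries. (The choice between $>r$ and $\ge r$ in defining $r$-disjointness does not affect this rank.) The map $(r_1,r_2,\dots)\mapsto(r_1,r_1+r_2,\dots)$ sends $T(X)$ into that subtree. Hence
$$\operatorname{trasdim}X=\operatorname{rk}T(X).$$
Pulling back covers shows that trasdim is monotone under coarse embeddings. It equals asdim when either is finite [R]. In particular $\operatorname{trasdim}\mathbb Z^n=n$.

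**Proposition 2.1.** *The trasdim of a graph $X$ is not a limit ordinal.*

*Proof.* Suppose $X=Y_1\cup\dots\cup Y_m$, where $Y_1$ is $1$-small and $Y_i$ is $(r_i+2r)$-small for $i\ge2$. By (1), $Y_i^{+r}$ is $r_i$-small for $i\ge2$. Let $Y=X\setminus\bigcup_{i\ge2}Y_i^{+r}$. Two points of $Y$ at distance at most $r$ are joined by a geodesic inside $Y_1$, so $Y$ is $r$-small. Therefore
$$(r,r_2,\dots,r_m)\in T(X)\ \Longrightarrow\ (1,r_2+2r,\dots,r_m+2r)\in T(X).$$
Thus the sequence $(1)$ has the largest rank among sequences of length one, and $\operatorname{rk}T(X)=\operatorname{rk}_{T(X)}(1)+1$. ∎

## 3. An upper bound for extensions

In this section $G$ is a countable group. For $E\subseteq G$, an *$E$-path* is a finite sequence with $x_{i+1}\in x_iE$.

The first lemma is a probabilistic substitute for the explicit staggered covers of [Y] and [ZW]. It uses the Lovász local lemma [AS, Chapter 5] in the following form. Suppose finitely many events are determined by independent variables, each event has probability at most $p$, and each shares variables with at most $d$ others. If $ep(d+1)\le1$, then some outcome avoids all the events.

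**Lemma 3.1.** *Let $E\subseteq G$ be finite and generate a subgroup $A\cong\mathbb Z^m$. For every $R>0$ there is a set $Z\subseteq G$ that is a union of $m$ sets, each $R$-small, such that the $E$-paths in $G\setminus Z$ have uniformly bounded diameter.*

*Proof.* If $m=0$, take $Z=\varnothing$. Otherwise let $\|\cdot\|$ be the sup norm on $A$, and put $w=\max_{a\in E}\|a\|$. Let $\ell\ge w$ be a large integer. In each left coset of $A$, choose one coset of the sublattice $\ell\mathbb Z^m$, and call its points *centres*.

For each centre $c$, choose $t_c\in\{\ell,\dots,2\ell-1\}$ uniformly and independently. Define a shell and a box by
$$Z_c=\{ca:a\in A,\ t_c<\|a\|\le t_c+w\}\ \subseteq\ Q_c=\{ca:a\in A,\ \|a\|\le3\ell\}.$$
Put $Z=\bigcup_cZ_c$. Every point has the form $ca$ with $c$ a centre and $\|a\|\le\ell$. An $E$-path that starts there and avoids $Z_c$ stays in $Q_c$. All boxes have the same finite diameter, so the assertion about paths holds for every choice of the $t_c$.

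Let $v$ be the cardinality of a closed ball of radius $mR$ in $G$, and put $u=7^mv$. For $x\in G$, consider the event that $B(x,mR)$ meets $Z_c$ for more than $m$ centres $c$.

Each point lies in at most $7^m$ boxes, so this event involves at most $u$ variables. A given shell meets the ball with probability at most $vw/\ell$. Hence the event has probability at most $(uvw/\ell)^{m+1}$. Each variable is involved in at most $v(6\ell+1)^m$ events, so each event shares variables with at most $uv(6\ell+1)^m$ others.

For large $\ell$, the local lemma applies to every finite set of these events. By compactness of the space of choices $(t_c)$, some choice avoids all of them. Fix such a choice.

For $x\in Z$ and $0\le i\le m$, let $I_i(x)$ be the set of centres whose shells meet $B(x,iR)$. These sets increase with $i$, and $|I_0(x)|\ge1$ and $|I_m(x)|\le m$. Colour $x$ by the least $i$ with $|I_i(x)|\le i$. Then $1\le i\le m$, and $I_{i-1}(x)=I_i(x)$ has exactly $i$ elements.

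If $x,y$ both have colour $i$ and $d(x,y)\le R$, then $I_{i-1}(x)\subseteq I_i(y)$, so $I_i(x)=I_i(y)$. Thus each $R$-component of a colour class lies within $mR$ of a single shell. The $m$ colour classes are therefore $R$-small. ∎

**Lemma 3.2.** *Let $N\trianglelefteq G$ and $\sigma\notin T(G/N)$.*

1. *There is a finite $E\subseteq N$ such that $\sigma\notin T(G/M)$ whenever $M\trianglelefteq G$ and $E\subseteq M\le N$.*
2. *If $N$ is locally finite, then $\sigma\notin T(G)$.*
3. *If $[N,N]$ is locally finite, there is $m$ such that $\sigma\tau\notin T(G)$ for every sequence $\tau$ of length $m$.*

*Proof.* Give quotients of $G$ the quotient metric, and let $\pi:G\to G/N$ be the projection. Write $\sigma=(r_1,\dots,r_p)$ and $G/N=Y_1\cup\dots\cup Y_p$, where the $r_i$-components of $Y_i$ have diameter at most $\Delta$. Put
$$E=\{g\in N:d(1,g)\le2\Delta+\max_ir_i\}.$$

We first prove:

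$(*)$ If the $E$-paths in $G\setminus Z$ have uniformly bounded diameter, then $\pi^{-1}(Y_i)\setminus Z^{+\Delta}$ is $r_i$-small for each $i$.

Let $x_0,x_1,\dots$ be a finite sequence in this set with steps at most $r_i$. Its projection stays in one $r_i$-component of $Y_i$. Hence there are $y_j\in x_0N$ with $d(x_j,y_j)\le\Delta$. The $y_j$ form an $E$-path in $G\setminus Z$. This proves $(*)$.

For part 2, $E$ generates a finite group, so we can take $Z=\varnothing$.

For part 1, apply $(*)$ to $G/M\to G/N$. The set corresponding to $E$ is the image of $E$ in $G/M$, which is trivial. Again take $Z=\varnothing$.

For part 3, the preimage in $N$ of the torsion subgroup of $N/[N,N]$ is locally finite and normal in $G$. By part 2 we may factor it out, and so assume that $N$ is torsion-free abelian. Then $\langle E\rangle\cong\mathbb Z^m$ for some $m$. Given $\tau$ of length $m$, apply Lemma 3.1 with $R$ exceeding every entry of $\tau$ by at least $2\Delta$. By (1), $Z^{+\Delta}$ is a union of $m$ sets that are small at the scales in $\tau$. By $(*)$, its complement is a union of $p$ sets that are small at the scales in $\sigma$. ∎

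Define the following notion by recursion on $\alpha$. A normal subgroup $N$ of a group $H$ has *height at most $\alpha$ in $H$* if $N=1$, or if for every finite $E\subseteq N$ there are $\beta<\alpha$ and normal subgroups $M'\le M\le N$ of $H$ such that:

- $E\subseteq M$;
- the commutator subgroup of $M/M'$ is locally finite;
- $M'$ has height at most $\beta$ in $H$.

**Theorem 3.3.** *If $N$ has height at most $\alpha$ in a countable group $G$, then*
$$\operatorname{trasdim}G\le\omega\alpha+\operatorname{trasdim}(G/N).$$

*Proof.* We show by induction on $\alpha$ that
$$\sigma\notin T(G/N)\ \Longrightarrow\ \operatorname{rk}_{T(G)}\sigma<\omega\alpha.\tag{2}$$
If $N=1$, the rank is $-1$. Otherwise take $E$ from Lemma 3.2(1), and then $M,M',\beta$ from the definition of height. We have $\sigma\notin T(G/M)$.

Lemma 3.2(3), applied to $M/M'\trianglelefteq G/M'$, gives $m$ such that $\sigma\tau\notin T(G/M')$ for every $\tau$ of length $m$. By induction, every such $\sigma\tau$ has rank less than $\omega\beta$ in $T(G)$. Hence $\operatorname{rk}_{T(G)}\sigma\le\omega\beta+m<\omega\alpha$, proving (2).

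We may assume that $T(G/N)$ has no infinite branch. Induction on rank in this tree, using (2) for extensions that leave it, gives
$$\operatorname{rk}_{T(G)}\sigma\le\omega\alpha+\operatorname{rk}_{T(G/N)}\sigma\qquad(\sigma\in T(G/N)).$$
Take $\sigma=\varnothing$. ∎

## 4. A homological obstruction

All chain complexes are over $\mathbb F_2$ and are nonnegatively graded. A *based complex* has a chosen basis in each degree, whose elements are called *cells*. It is augmented by sending each $0$-cell to $1$, and we require the augmentation to vanish on boundaries.

We use the acyclic carrier theorem [M, §13]. Suppose each cell $c$ is assigned an acyclic subcomplex $\Phi(c)$ of an augmented target complex, with $\Phi(c')\subseteq\Phi(c)$ whenever $c'$ occurs in $\partial c$. Then there is an augmentation-preserving chain map sending each $c$ into $\Phi(c)$. Any two such maps are chain homotopic by a homotopy that also sends each $c$ into $\Phi(c)$.

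A *complex over a metric space $X$* is a based complex $C$ in which each cell $c$ has a nonempty finite *support* $|c|\subseteq X$. We require that $0$-cells have one-point supports, and that $|c'|\subseteq|c|$ whenever $c'$ occurs in $\partial c$. The support of a chain is the union of the supports of its cells, and $|C|$ is the union of all supports.

Give $\mathbb R^k$ the sup norm. Let $K$ be the cellular chain complex of its standard decomposition into unit cubes and their faces.

**Definition.** A *$k$-system over $X$* is a triple $(C,f,h)$ consisting of a complex $C$ over $X$, an augmentation-preserving chain map $f:K\to C$, and a bornologous map $h:|C|\to\mathbb R^k$, such that for some constant $b$,
$$h(|f(Q)|)\subseteq Q^{+b}\quad\text{for every cell }Q\text{ of }K.\tag{3}$$
A nondecreasing sequence of positive integers $(s_1,\dots,s_m)$ is a *profile* of the system if every $q$-cell of $C$ has support of diameter at most $s_q$, for $1\le q\le m$.

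Let $S(X)$ be the tree consisting of the empty sequence and all $(s_1,\dots,s_m)$ that are profiles of some $k$-system over $X$ with $k>m$.

For example, $K$ itself gives a $k$-system over $\mathbb Z^k$: support each cube on its vertices, and let $f$ be the identity and $h$ the inclusion. Hence
$$\operatorname{rk}S(\mathbb Z^k)\ge k-1.\tag{4}$$

For an indexed cover $\mathcal U$ of $X$, let $V(\mathcal U)$ be the simplicial complex whose simplices are the nonempty finite subsets of members of $\mathcal U$. Let $V(\mathcal U)[B]$ be the subcomplex induced on $B\subseteq X$. For $\ell\ge1$, call $\mathcal U$ *$\ell$-thin* if, after discarding at most one member, every point lies in at most $\ell$ members.

**Lemma 4.1.** *If $\mathcal U$ is $\ell$-thin and $B$ is finite, then $H_q(V(\mathcal U)[B])=0$ for all $q\ge\ell$.*

*Proof.* The complex is covered by the finitely many full simplices on the nonempty sets $U\cap B$. Their intersections are simplices or empty. By the nerve theorem, the complex is homotopy equivalent to the nerve of this cover.

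If the nerve has no vertex corresponding to a discarded member, its dimension is less than $\ell$. Otherwise the closed star of that vertex is contractible, and every simplex outside the star has dimension less than $\ell$. In both cases the homology vanishes in degrees at least $\ell$. ∎

**Proposition 4.2.** *Let $(s_1,\dots,s_m)\in S(X)$, and let $\mathcal U_0=\{X\},\mathcal U_1,\dots,\mathcal U_p$ be covers of $X$, where $p\ge1$. Suppose that for each $j\ge1$ there is $\ell_j\in\{1,\dots,m\}$ such that:*

- *$\mathcal U_j$ is $\ell_j$-thin;*
- *every simplex of $V(\mathcal U_{j-1})$ of diameter at most $s_{\ell_j}$ belongs to $V(\mathcal U_j)$.*

*Then $\mathcal U_p$ is not uniformly bounded.*

*Proof.* Take a $k$-system $(C,f,h)$ with this profile and $k>m$. Write $V_j=V(\mathcal U_j)$. We construct augmentation-preserving chain maps $\varphi_j:C\to C_*(V_j)$ such that $\varphi_j(c)$ lies in $V_j[|c|]$ for every cell $c$.

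Each $V_0[|c|]$ is a simplex, so $\varphi_0$ exists by the acyclic carrier theorem. Given $\varphi_{j-1}$, put $\varphi_j=\varphi_{j-1}$ in degrees at most $\ell_j$. The second hypothesis allows this.

Extend to higher degrees by induction. If $c$ has degree $q>\ell_j$, then $\varphi_j(\partial c)$ is a $(q-1)$-cycle in $V_j[|c|]$. By Lemma 4.1 it bounds a chain there, which we take as $\varphi_j(c)$.

Now suppose that $\mathcal U_p$ is uniformly bounded. Since $h$ is bornologous, there is $b'$ such that $h$ maps the vertex set of each simplex of $V_p[|C|]$ to a set of diameter at most $b'$. Choose an integer $R>b+b'$. Let $\Sigma$ be the boundary of $[-R,R]^k$, let $z\in K_{k-1}$ be its fundamental cycle, and put
$$B=\bigcup_{Q\subseteq\Sigma}|f(Q)|.$$
The set $B$ is finite, and $h(B)\subseteq\Sigma^{+b}$. So $h$ extends affinely to a continuous map
$$\bar h:V_p[B]\to\mathbb R^k\setminus\{0\}.$$

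Order $B$, so that simplicial chains can be regarded as singular chains. By (3), the chain map $\bar h_*\varphi_pf$ sends each cell $Q\subseteq\Sigma$ to a singular chain in the convex set $Q^{+b}$, which misses $0$. So does the chain map obtained by triangulating $\Sigma$ and including it in $\mathbb R^k\setminus\{0\}$. By the acyclic carrier theorem these maps are chain homotopic. Therefore $\bar h_*\varphi_pf(z)$ is nonzero in $H_{k-1}(\mathbb R^k\setminus\{0\})$.

But $k-1\ge m\ge\ell_p$, so $\varphi_pf(z)$ bounds in $V_p[B]$ by Lemma 4.1. This is a contradiction. ∎

A family is *$R$-disjoint* if distinct members are more than $R$ apart. A space $X$ has *sFDC* [DZ] if for every sequence $R_1<R_2<\cdots$ there are $p\ge1$ and families of subsets $\mathcal V_0=\{X\},\mathcal V_1,\dots,\mathcal V_p$ such that:

- each member of $\mathcal V_{j-1}$ is the union of the members of two $R_j$-disjoint subfamilies of $\mathcal V_j$;
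- $\mathcal V_p$ is uniformly bounded.

**Theorem 4.3.** *For every nonempty metric space $X$:*

1. *$\operatorname{trasdim}X\ge\operatorname{rk}S(X)$;*
2. *if $S(X)$ has an infinite branch, then $X$ does not have sFDC.*

*Proof.* For part 1, it suffices to show that $(s_1,\dots,s_m)\in S(X)$ implies $(2s_1,\dots,2s_m)\in T(X)$. Suppose instead that $X=Y_1\cup\dots\cup Y_m$ with each $Y_i$ being $2s_i$-small.

Let $\mathcal U_j$ consist of the set $X_j=X\setminus(Y_1\cup\dots\cup Y_j)$ and all sets $W^{+s_i}$, where $i\le j$ and $W$ is a $2s_i$-component of $Y_i$. For fixed $i$ the latter sets are disjoint, so $\mathcal U_j$ is $j$-thin.

A subset of $X_{j-1}$ of diameter at most $s_j$ either lies in $X_j$, or meets a $2s_j$-component $W$ of $Y_j$ and so lies in $W^{+s_j}$. Thus Proposition 4.2 applies with $\ell_j=j$. But $X_m=\varnothing$, so $\mathcal U_m$ is uniformly bounded, a contradiction.

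For part 2, let $(s_q)$ be an infinite branch. Put $w_j=\sum_{i=1}^js_{2^i}$ and $R_j=2w_j+1$. Suppose families $\mathcal V_j$ as in the definition of sFDC exist.

We construct, at each stage $j$, an indexed family of pairs $(U,W)$ with $W\in\mathcal V_j$ and $U\subseteq W^{+w_j}$. Start with $(X,X)$. At stage $j$, replace each pair $(U,W)$ by the pairs
$$\big(U\cap(W')^{+w_j},\ W'\big),$$
where $W'$ runs over the two subfamilies decomposing $W$. Each point of $U$ lies in at most two of the new sets. Each nonempty subset of $U$ of diameter at most $s_{2^j}$ lies in one of them.

The first entries of the pairs at stage $j$ therefore form a cover $\mathcal U_j$ of multiplicity at most $2^j$. Proposition 4.2 applies with $\ell_j=2^j$ and $m=2^p$. But $\mathcal U_p$ is uniformly bounded, a contradiction. ∎

## 5. Constructing systems

**Lemma 5.1.** *Let $\iota:X\to X'$ be a coarse embedding with $d(\iota x,\iota y)\le\rho(d(x,y))$, where $\rho$ is nondecreasing and takes positive integer values. If $X$ carries a $k$-system with profile $(s_q)$, then $X'$ carries one with profile $(\rho(s_q))$. In particular, $\operatorname{rk}S(X)\le\operatorname{rk}S(X')$.*

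*Proof.* Keep $C$ and $f$, and replace each support by its image. Let $h'$ be the composite of $h$ with a section $\iota(|C|)\to|C|$ of $\iota$. Since $\iota$ is a coarse embedding, $h'$ is bornologous and $h'\iota$ is at bounded distance from $h$. Thus (3) persists. ∎

**Lemma 5.2.** *If a graph $X$ carries a $k$-system with profile $(s_1,\dots,s_m)$, where $m\ge1$, then it carries one with profile $(1,3s_2,\dots,3s_m)$.*

*Proof.* Let $\Gamma$ be the chain complex of the subgraph induced on $|C|^{+s_1}$, with each cell supported on its vertices. Define a chain map $u:C_{\le1}\to\Gamma$ as follows. Send each $0$-cell to its support point. For a $1$-cell $c$, the chain $u(\partial c)$ is a sum of an even number of points of $|c|$. Pair these points, and let $u(c)$ be the sum of geodesics joining the pairs. Then $|u(c)|\subseteq|c|^{+s_1}$.

Let $\widetilde C$ equal $\Gamma$ in degrees at most $1$ and $C$ in higher degrees, with differential $u\partial$ in degree $2$. Extending $u$ by the identity gives an augmentation-preserving chain map $u:C\to\widetilde C$.

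In degrees at least $2$, inductively enlarge each support $|c|$ by the support of the new boundary of $c$. The enlarged support lies in $|c|^{+s_1}$. For a $q$-cell with $q\le m$, its diameter is at most $s_q+2s_1\le3s_q$.

Replace $f$ by $uf$. Replace $h$ by its composite with a retraction $|C|^{+s_1}\to|C|$ that moves points by at most $s_1$. This map is bornologous, and (3) holds with a larger constant. ∎

The next lemma is the main step. It combines two $k$-systems into one, and the ranges of degrees in which their cells are small add up.

**Lemma 5.3 (splicing).** *Suppose $X$ and $X'$ carry $k$-systems with profiles $(s_1,\dots,s_m)$ and $(s'_1,\dots,s'_m)$. Let $1\le a<m$. Then $X\times X'$ carries a $k$-system with profile*
$$s''_q=\begin{cases}s_1+s'_a,&q\le a+1,\\ s_{q-a}+s'_{q-1},&a+1<q\le m.\end{cases}$$

*Proof.* Let the two systems be $(C,f,h)$ and $(C',f',h')$, with constants $b,b'$ in (3).

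*Step 1: the complex.* Put
$$D^-=C_{\le1}\otimes C'_{\le a},\qquad D^+=(C/C_{\le1})\otimes(C'/C'_{\le a}),$$
and lower all degrees in $D^+$ by one. Then $D^-$ lies in degrees at most $a+1$, and $D^+$ lies in degrees at least $a+2$. Join them into one complex $(D,\delta)$ using
$$\partial\otimes\partial:\ D^+_{a+2}=C_2\otimes C'_{a+1}\longrightarrow C_1\otimes C'_a=D^-_{a+1}.$$
Both adjacent composites vanish because $\partial^2=0$.

Give a cell $x\otimes y$ the support $|x|\times|y|$. This makes $D$ a complex over $X\times X'$. A $q$-cell of $D^+$ has bidegree $(i,j)$ with $i\ge2$, $j\ge a+1$ and $i+j=q+1$. Hence $i\le q-a$ and $j\le q-1$, which gives the stated diameter bounds.

*Step 2: a chain map of degree $-1$.* For cells $x,y$ of degrees $i,j$, define $\Theta:C\otimes C'\to D$ by
$$\Theta(x\otimes y)=\begin{cases}x\otimes y\in D^+,&i\ge2,\ j>a,\\ \partial x\otimes y\in D^-,&i=2,\ j\le a,\\ 0,&\text{otherwise.}\end{cases}$$
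This map does not enlarge supports. It satisfies $\delta\Theta=\Theta\partial$, because both sides take the following values on $x\otimes y$:

| | $j\le a$ | $j=a+1$ | $j>a+1$ |
|---|---|---|---|
| $i\le1$ | $0$ | $0$ | $0$ |
| $i=2$ | $\partial x\otimes\partial y$ | $\partial x\otimes\partial y$ | $x\otimes\partial y$ |
| $i\ge3$ | $0$ | $\partial x\otimes y$ | $\partial x\otimes y+x\otimes\partial y$ |

*Step 3: a homotopy between the two axes.* Identify $K\otimes K$ with the cubical chain complex of $\mathbb R^k\times\mathbb R^k$. Let $o\in K_0$ be the origin.

For an integer $p$, let $\Phi(\{p\})\subseteq\mathbb R^2$ be the union of the grid edges in the strip $p\le u+v\le p+1$. This is an infinite staircase. Let $\Phi([p,p+1])$ be the union of the unit grid squares in the strip $p\le u+v\le p+2$. This is a chain of squares meeting at corners, and it contains both $\Phi(\{p\})$ and $\Phi(\{p+1\})$. Each $\Phi(I)$ is contractible and contains $I\times\{0\}$ and $\{0\}\times I$.

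For a cube $Q=I_1\times\dots\times I_k$, put
$$\Phi(Q)=\prod_i\Phi(I_i)\subseteq(\mathbb R^2)^k=\mathbb R^k\times\mathbb R^k.$$
This is an acyclic carrier for both chain maps $z\mapsto z\otimes o$ and $z\mapsto o\otimes z$. So there is a map $H:K\to K\otimes K$ of degree $1$, with $H(Q)$ lying in $\Phi(Q)$, such that
$$(\partial H+H\partial)z=z\otimes o+o\otimes z.$$
By construction,
$$(u,v)\in\Phi(Q)\ \Longrightarrow\ u+v\in Q^{+1}.\tag{5}$$

*Step 4: the system.* Let $P:C\to C_{\le1}$ be the graded linear projection. Define
$$f''(z)=\Theta(f\otimes f')H(z)+Pf(z)\otimes f'(o),\qquad h''(x,x')=h(x)+h'(x').$$
The map $h''$ is bornologous. By Steps 2 and 3,
$$(\delta f''+f''\partial)z=\Theta\big(f(z)\otimes f'(o)\big)+\Theta\big(f(o)\otimes f'(z)\big)+(\partial P+P\partial)f(z)\otimes f'(o).$$
The middle term is zero. The other two both equal $\partial f(z)\otimes f'(o)$ if $z$ has degree $2$, and both vanish otherwise. Since we work over $\mathbb F_2$, the map $f''$ is a chain map.

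The map $\Theta$ vanishes in degree $1$. So $f''(z)=f(z)\otimes f'(o)$ for every vertex $z$, and $f''$ preserves the augmentation.

Finally, if $Q_1\times Q_2$ occurs in $H(Q)$, then (3) and (5) give
$$h''\big(|f(Q_1)|\times|f'(Q_2)|\big)\subseteq(Q_1+Q_2)^{+(b+b')}\subseteq Q^{+(b+b'+1)}.$$
The support of $Pf(Q)\otimes f'(o)$ is also mapped into $Q^{+(b+b'+1)}$. Thus $(D,f'',h'')$ satisfies (3). ∎

**Proposition 5.4.** *Let $X$ be a graph and $\lambda$ a limit ordinal. If $\operatorname{rk}S(X)\ge\lambda$, then $\operatorname{rk}S(X^n)\ge\lambda+n$ for all $n\ge1$.*

*Proof.* If $(s_1,\dots,s_m)\in S(X)$ and $m\ge n$, then
$$(\underbrace{n,\dots,n}_{n},\,3ns_{n+1},\dots,3ns_m)\in S(X^n),\tag{6}$$
witnessed by a system with the same $k$. For $n=1$ this is Lemma 5.2. For $n>1$, apply Lemma 5.3 with $a=n-1$ to the systems already obtained over $X$ and $X^{n-1}$.

Let $\gamma$ be the supremum of the ranks of the sequences of length $n$ in $S(X)$. Then $\lambda\le\operatorname{rk}S(X)\le\gamma+n$. Since $\lambda$ is a limit ordinal, $\gamma\ge\lambda$. By (6), the sequence $(n,\dots,n)$ of length $n$ has rank at least $\gamma$ in $S(X^n)$. So the empty sequence has rank at least $\lambda+n$. ∎

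**Corollary 5.5.** *Let $(L_\alpha)$ be finitely generated groups indexed by an initial segment of the countable ordinals. Suppose that $L_0\cong\mathbb Z$, and that $L_\beta^n$ embeds in $L_\alpha$ for all $\beta<\alpha$ and all $n$. Then $\operatorname{trasdim}L_\alpha^n\ge\omega\alpha+n$ for all $\alpha$ and all $n\ge1$.*

*Proof.* For $\alpha=0$, use $\operatorname{trasdim}\mathbb Z^n=n$. For $\alpha\ge1$, we prove by induction that $\operatorname{rk}S(L_\alpha^n)\ge\omega\alpha+n$. This suffices by Theorem 4.3.

Lemma 5.1, inequality (4) and the inductive hypothesis give
$$\operatorname{rk}S(L_\alpha)\ge\sup_{\beta<\alpha,\ n\ge1}\big(\omega\beta+(n-1)\big)=\omega\alpha.$$
Now apply Proposition 5.4. ∎

## 6. Proofs of Theorems A, B and C

### Proof of Theorem A

We use a variant of the Neumann–Neumann embedding [NN]. Let the infinite dihedral group $D_\infty$ act on $\mathbb Z$ by the maps $x\mapsto\pm x+c$. For a group $P$, write $P^{\mathbb Z}$ for the group of all functions $\mathbb Z\to P$, and $P^{(\mathbb Z)}$ for the subgroup of finitely supported functions. The group $D_\infty$ acts on both by permuting coordinates.

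**Construction.** For each countable ordinal $\alpha$ we define a group $G_\alpha$ generated by three elements of order at most $2$. Given $G_\beta$ for all $\beta<\alpha$, put
$$P=\bigoplus_{\beta<\alpha}G_\beta.$$
This is the trivial group when $\alpha=0$. Choose generators $x_1,x_2,\dots$ of $P$ with $x_i^2=1$. Define $g\in P^{\mathbb Z}$ by $g(2^i)=x_i$ for $i\ge1$, and $g=1$ elsewhere. Put
$$G_\alpha=\langle g,D_\infty\rangle\le P^{\mathbb Z}\rtimes D_\infty,\qquad L_\alpha=[G_\alpha,G_\alpha],\qquad N_\alpha=[P,P]^{(\mathbb Z)}.$$
The abelianization of $G_\alpha$ is finite, so $L_\alpha$ has finite index and is finitely generated. Also $G_0=D_\infty$ and $L_0\cong\mathbb Z$.

**Claim 1.** *$N_\alpha\le L_\alpha$, and $N_\alpha$ contains a copy of $L_\beta^n$ for all $\beta<\alpha$ and all $n$.*

Let $g_i(t)=g(t+2^i)$, a conjugate of $g$ in $G_\alpha$. If $i\ne j$, the equation $2^a-2^i=2^b-2^j$ forces $a=i$ and $b=j$. So the supports of $g_i$ and $g_j$ meet at most in $0$. Hence $[g_i,g_j]$ is trivial away from $0$, and its value at $0$ is $[x_i,x_j]$.

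Conjugation by $g_l$ conjugates this value by $x_l$. Since $[P,P]$ is the normal closure of the elements $[x_i,x_j]$, the group $L_\alpha$ contains the copy of $[P,P]$ at coordinate $0$. Translating gives $N_\alpha\le L_\alpha$. The second assertion follows from $[P,P]=\bigoplus_{\beta<\alpha}L_\beta$.

**Claim 2.** *$N_\alpha$ is normal in $G_\alpha$, and the kernel of $G_\alpha/N_\alpha\to D_\infty$ is locally finite.*

The subgroup $N_\alpha$ is normal in all of $P^{\mathbb Z}\rtimes D_\infty$. The kernel is generated by the images of the $D_\infty$-translates of $g$. The set $\{2^i:i\ge1\}$ has finite intersection with its image under any reflection or nontrivial translation. So any two translates of $g$ commute modulo $N_\alpha$. The kernel is therefore abelian of exponent at most $2$, which proves the claim.

By induction, Claim 2 shows that every $G_\alpha$ is elementary amenable. Since $[D_\infty,D_\infty]$ is abelian, it also shows that the commutator subgroup of $L_\alpha/N_\alpha$ is locally finite.

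**Claim 3.** *$N_\alpha$ has height at most $\alpha$ in $G_\alpha$.*

We need three facts, each proved by induction on $\gamma$.

- (i) If $N\le H'\le H$ and $N$ has height at most $\gamma$ in $H$, then the same holds in $H'$. Use the same subgroups $M,M'$.
- (ii) If each $A_i$ has height at most $\gamma$ in $H_i$, then $\bigoplus A_i$ has height at most $\gamma$ in $\bigoplus H_i$. A finite set $E$ involves finitely many coordinates. Choose $M_i,M_i',\beta_i$ for those coordinates, and use $\bigoplus M_i$, $\bigoplus M_i'$ and $\max\beta_i$.
- (iii) If $N$ has height at most $\gamma$ in $P$, then $N^{(\mathbb Z)}$ has height at most $\gamma$ in $P^{\mathbb Z}\rtimes D_\infty$. Choose $M,M'$ for the finite set of values taken by elements of $E$, and use $M^{(\mathbb Z)}$ and $(M')^{(\mathbb Z)}$.

Assume Claim 3 for all $\beta<\alpha$. Taking $M=L_\beta$ and $M'=N_\beta$ shows that $L_\beta$ has height at most $\beta+1\le\alpha$ in $G_\beta$. By (ii), $[P,P]$ has height at most $\alpha$ in $P$. Facts (iii) and (i) now give Claim 3 for $\alpha$.

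**The dimensions.** Let $n\ge1$. Claim 2 and Lemma 3.2(2) give
$$\operatorname{trasdim}\big((G_\alpha/N_\alpha)^n\big)\le\operatorname{trasdim}D_\infty^n=n.$$
By Claim 3 and (ii), $N_\alpha^n$ has height at most $\alpha$ in $G_\alpha^n$. So Theorem 3.3 gives $\operatorname{trasdim}G_\alpha^n\le\omega\alpha+n$. Claim 1 and Corollary 5.5 give the reverse inequality. Hence
$$\operatorname{trasdim}G_\alpha^n=\omega\alpha+n.$$
The elementary amenable group $G_\alpha\wr(\mathbb Z/n\mathbb Z)$ is generated by four elements and contains $G_\alpha^n$ with finite index. This realizes every countable successor ordinal, and the trivial group realizes $0$. Proposition 2.1 excludes limit ordinals for finitely generated groups. This proves part 2.

For $\alpha\ge1$, the group $N_\alpha$ has height at most $\alpha$ in itself by (i). Thus $\operatorname{trasdim}N_\alpha\le\omega\alpha$ by Theorem 3.3. It contains $L_\beta^n$ for all $\beta<\alpha$ and all $n$, so equality holds. This realizes every countable limit ordinal and completes part 1. ∎

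### Proof of Theorem B

A solvable normal subgroup of derived length at most $d$ has height at most $d$, as its derived series shows. Theorem 3.3 with $N=G$ gives the first assertion.

For $d\ge1$, the kernel of the natural map $W_d^n\to\mathbb Z^n$ has derived length at most $d$. Hence $\operatorname{trasdim}W_d^n\le\omega d+n$, and this also holds for $d=0$. Since $W_{d+1}$ contains every finite power of $W_d$, Corollary 5.5 gives equality. ∎

### Proof of Theorem C

Let $\rho$ be a control function, as in Lemma 5.1, for a coarse embedding $G\times G\to G$. We may assume $\rho(t)\ge t$. Define
$$t_1=t_2=\rho(2),\qquad t_q=\rho(6t_{q-1})\quad(q\ge3).$$

Fix $m\ge2$. The Cayley graph of $G$ contains a bi-infinite geodesic, and every finite power of $G$ coarsely embeds in $G$. So $\mathbb Z^{m+1}$ coarsely embeds in $G$. By (4) and Lemma 5.1, $S(G)$ contains some sequence $(s_1,\dots,s_m)$.

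Take a system witnessing this and apply Lemma 5.2. Splice the result with itself using Lemma 5.3 with $a=1$. Then push forward to $G$ by Lemma 5.1. We obtain
$$\big(\rho(2),\rho(2),\rho(6s_2),\dots,\rho(6s_{m-1})\big)\in S(G).$$
Performing this operation $m$ times yields $(t_1,\dots,t_m)$, whatever the initial sequence was. Since $m$ is arbitrary, $(t_q)$ is an infinite branch of $S(G)$. Both conclusions follow from Theorem 4.3.

The first Grigorchuk group is infinite, finitely generated and commensurable with its square (see [S]). Thompson's group $F$ is finitely generated and contains $F\times F$ as the stabilizer of $1/2$ (see [CFP]). So the theorem applies to both. ∎

## 7. The pair (trasdim, coasdim)

We recall the definition from [WZ1], in the form used in [WZR]. Put $\operatorname{coasdim}\varnothing=-1$. For $\lambda$ zero or a limit ordinal, $\operatorname{coasdim}X\le\lambda+n$ means that for every $r$ there are $n+1$ subsets, each $r$-small, whose union has complement of coasdim less than $\lambda$. The value is $\infty$ if there is no ordinal bound.

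Pulling back and using induction shows that coasdim is monotone under coarse embeddings. We also use the following facts from [WZ1, WZ2], all recorded in [WZR]:

- coasdim equals asdim when either is finite;
- the coasdim of a union of two subspaces is at most the maximum of their coasdims;
- $\operatorname{trasdim}X\le\operatorname{coasdim}X$.

The next lemma adapts an argument of [WZ1].

**Lemma 7.1.** *Let $H$ be a countable group with $\operatorname{asdim}H>n$, let $Y$ be a metric space, and let $\lambda$ be a limit ordinal. If $\operatorname{coasdim}(Y\times H)\le\lambda+n$, then $\operatorname{coasdim}(Y\times H)<\lambda$. In particular, a countable group of infinite asymptotic dimension has coasdim $\infty$.*

*Proof.* Choose $r$ such that $H$ is not a union of $n+1$ sets that are $r$-small. Take $n+1$ subsets of $Y\times H$, with $r$-components of diameter at most some $\Delta$, whose union has complement $Z$ of coasdim less than $\lambda$.

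By compactness of the space of $(n+1)$-colourings of $H$, some finite $E\subseteq H$ cannot be covered by $n+1$ sets whose $r$-components have diameter at most $\Delta$. Hence $Z$ meets every set $\{y\}\times gE$. So $Z$ is coarsely dense, and $\operatorname{coasdim}(Y\times H)=\operatorname{coasdim}Z<\lambda$.

For the last assertion, take $Y$ to be a point. ∎

Let $A=\bigoplus_{i\ge1}\mathbb Z$, with norm $\sum_i i|x_i|$. Then $\operatorname{trasdim}A\le\omega$ by Theorem B, and $\operatorname{coasdim}A=\infty$ by Lemma 7.1.

**Lemma 7.2.** *If $\lambda$ is zero or a countable limit ordinal, there is $Y_\lambda\subseteq A$ with $\operatorname{coasdim}(Y_\lambda\times\mathbb Z^n)=\lambda+n$ for every $n\ge0$.*

*Proof.* Take $Y_0=\{0\}$ and proceed by induction. For $\lambda>0$, choose ordinals $\lambda_j+n_j<\lambda$, for $j\ge1$, with supremum $\lambda$. Here each $\lambda_j$ is zero or a limit ordinal, and each $n_j$ is finite.

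Let $A_j\le A$ consist of the sequences supported on indices greater than $j$. Since $A_j\cong A\times\mathbb Z^{n_j}$, it contains a subset $Z_j$ coarsely equivalent to $Y_{\lambda_j}\times\mathbb Z^{n_j}$. Put $Y_\lambda=\bigcup_jZ_j$.

For an integer $r\ge1$, distinct points of $A_r$ are more than $r$ apart. So $A_r\times\mathbb Z^n$ is a union of $n+1$ sets that are $r$-small. The part of $Y_\lambda\times\mathbb Z^n$ outside it lies in $\bigcup_{j<r}Z_j\times\mathbb Z^n$, which has coasdim less than $\lambda$. Hence $\operatorname{coasdim}(Y_\lambda\times\mathbb Z^n)\le\lambda+n$.

By monotonicity this coasdim is at least $\lambda$. For $n\ge1$, Lemma 7.1 with $H=\mathbb Z^n$ then rules out the bound $\lambda+(n-1)$. ∎

**Proof of Theorem D.** Necessity follows from the facts recalled above. The pairs $(n,n)$ are realized by $\mathbb Z^n$, and $(\infty,\infty)$ by the groups of Theorem C.

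Let $\omega\le\xi\le\eta$ with $\xi$ countable. If $\eta=\infty$, put $Y=A$. If $\eta=\lambda+n$, put $Y=Y_\lambda\times\mathbb Z^n$. In both cases $Y$ coarsely embeds in $A$, so $\operatorname{trasdim}Y\le\omega$, while $\operatorname{coasdim}Y=\eta$.

Let $X$ be the wedge of $Y$ with the Wu–Zhu–Radul space $X_\xi$. Distances between the two parts are measured through their common point. Then $\operatorname{coasdim}X=\max(\xi,\eta)=\eta$.

The union of an $r$-small subset of $X_\xi$ and an $r$-small subset of $Y$ is $r$-small, because only components meeting the $r$-ball around the common point can merge. Therefore $T(X)=T(X_\xi)\cup T(Y)$. By induction on rank, the rank of a union of two trees is the maximum of their ranks. So $\operatorname{trasdim}X=\xi$. ∎
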